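\documentclass[a4paper,12pt,oneside]{amsart}
\usepackage[left=2.7cm,right=2.7cm,top=3.5cm,bottom=3cm]{geometry}
\usepackage{amsmath,amssymb}
\newcommand{\ov}{\overline}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fL}{\mathfrak{L}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\ord}{ord}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
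\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Mordell-Weil ranks in $p$-adic Lie extensions]{Mordell-Weil ranks of elliptic curves in $p$-adic Lie extensions of function fields of characteristic $0$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be the function field of a complex curve, $E/K$ a non-isotrivial elliptic curve and $L/K$ a $p$-adic Lie extension ramified at finitely many places. Ellenberg asked whether the rank of $E$ is bounded in the layers of $L$. We prove that it is, for every prime $p$, provided that no simple quotient of the Lie algebra of $\Gal(L/K)$ is everywhere unramified. In this case $E(L)$ is finitely generated unless it contains all the $p$-power torsion of $E$. The proof rests on a unique continuation theorem for Kummer classes along paths in Berkovich curves.

\vspace{.4cm}

\noindent{\sc R\'esum\'e.} Soient $K$ le corps des fonctions d'une courbe complexe, $E/K$ une courbe elliptique non isotriviale et $L/K$ une extension de Lie $p$-adique ramifi\'ee en un nombre fini de places. Nous montrons que $E(L)$ est de rang fini d\`es qu'aucun quotient simple de l'alg\`ebre de Lie de $\Gal(L/K)$ n'est partout non ramifi\'e.
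\end{abstract}

\maketitle

\section{Introduction}
Let $K$ be the function field of a smooth projective curve over $\C$ and let $E/K$ be an elliptic curve with $j(E)\notin\C$. Fix a prime $p$ and a Galois extension $L/K$, unramified outside a finite set of places, whose Galois group $G$ is a $p$-adic Lie group. By the Lang-N\'eron theorem $E(F)$ is finitely generated for every finite subextension $F$ of $L/K$. Ellenberg \cite{El} asked whether the ranks of these groups are bounded, and under what circumstances their union $E(L)$ is finitely generated.

Let $\fg$ be the Lie algebra of $G$. Every inertia group of $L/K$ is procyclic, so its Lie algebra is either $0$ or a line in $\fg$. We call a quotient $\fg/\fb$ \emph{unramified} if the ideal $\fb$ contains all these lines. As usual, simple Lie algebras are non-abelian. In section \ref{SecMain} we prove the following.

\begin{thm}\label{Thm1}
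Assume that no simple quotient of $\fg$ is unramified. Then $E(L)$ has finite rank.
\end{thm}

\begin{thm}\label{Thm2}
Under the same assumption, $E(L)$ is finitely generated if and only if it does not contain $E[p^\infty]$.
\end{thm}

No condition is imposed on $p$, on the reduction of $E$ or on the field of definition of the tower. The assumption holds, for instance, if $\fg$ is solvable, or if $\fg$ is simple and one inertia group is infinite.

\begin{rem}
1. We do not settle the case in which $\fg$ has an unramified simple quotient. Remark \ref{RemLeft} says exactly what is missing.

2. The other hypotheses are necessary. The rank can be infinite in finitely ramified pro-$2$ extensions which are not analytic \cite[\S6.3]{DT}, and in $\Z_p$-extensions in positive characteristic \cite{Ul}. It can also be infinite for isotrivial curves: for $p\neq 11$ the $n+1$ degeneracy maps $X_0(11p^n)\to X_0(11)$ are independent points of the constant curve $X_0(11)$ (compare \cite{Ha}).

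3. Both theorems hold over any algebraically closed constant field of characteristic $0$. Indeed $E$, $L$ and any countable set of points are defined over a countable algebraically closed subfield, which embeds in $\C$.
\end{rem}

The first examples of bounded rank in towers of complex function fields concern the fields $\C(t^{1/n})$: see Stiller \cite{St} and Fastenberg \cite{Fa}. Upper bounds which grow with the layer were given by Silverman \cite{Si} for unramified abelian covers, and by Ellenberg \cite{El} and P\'al \cite{Pa} for more general Galois covers. Ellenberg also brought Iwasawa modules into the problem and proved finite generation in certain $\Z_p$-towers, under hypotheses on $p$ and on the Galois action on a Selmer group \cite[Theorem 4.4]{El}. Recently Dolce and Tropeano \cite{DT} settled the case of abelian towers, for arbitrary abelian varieties. They decompose the Mordell-Weil group along characters and follow a Frobenius operator through cohomology groups of bounded dimension. When $\fg$ is not abelian the irreducible representations of $G$ have unbounded dimension, and we argue in a different way.

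The starting point is a control theorem and Nakayama's Lemma, as in \cite{El} and \cite{BL}: they show that $E(L)\otimes\Q_p/\Z_p$ is cofinitely generated over the Iwasawa algebra. We then identify $\C$ with $\C_p$. At a point of the Berkovich curve where $|j(E)|>1$, all Kummer classes take values in one line of the Tate module. Our main tool, Theorem \ref{UC}, says that such a condition propagates along any path on which the tower is wildly ramified in a given direction, once a negligible part of the Iwasawa module is discarded. A short path through a supersingular disc joins two points with different lines. Hence the classes vanish locally, and this contradicts the injectivity of the Manin map.

The computations on ramification groups are collected in an Appendix.

\section{The setting and the Mordell-Weil module}
\subsection{Notations}
\subsubsection{Fields} Algebraic extensions of $K$ are taken in a fixed algebraic closure $\ov K$. We write $B_F$ for the smooth projective curve with function field $F$. We fix a finite set $S$ of places of $K$ containing the places ramified in $L$ and those of bad reduction for $E$. The same letter denotes the places above $S$ in any extension.

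\subsubsection{Groups}\label{Groups} Our reference for $p$-adic Lie groups is \cite{DDMS}. We call a group $H$ \emph{small} if it is a uniform pro-$p$ group whose Lie lattice $\fL_H=\log H$ satisfies $[\fL_H,\fL_H]\subset p^2\fL_H$. Every compact $p$-adic Lie group has a small open subgroup. Closed subgroups of a small group of dimension $d$ are generated by at most $d$ elements.

For $H$ small put $H_n=\exp(p^n\fL_H)$; this is the set of $p^n$-th powers in $H$. Let $\fL_H^*=\Hom(\fL_H,\Z_p)$. For $\xi\in\fL_H^*$ and $k\le n$ there is a homomorphism
\[ \chi^k_{n,\xi}\colon H_n\to\Z/p^k,\qquad h\mapsto p^{-n}\xi(\log h), \]
and all characters of the abelian group $H_n/H_{n+k}$ have this form. An element of a lattice is \emph{primitive} if it is not divisible by $p$.

If $H$ is the Galois group of an extension of $F$, then $F_n$ is the fixed field of $H_n$ and $F_n(\xi,k)$ is the fixed field of the kernel of $\chi^k_{n,\xi}$. We fix a compatible system of $p$-power roots of unity and use it to identify $\Z/p^k$ with $\boldsymbol\mu_{p^k}$.

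\subsubsection{Elliptic curves}\label{Standing} Since $j(E)$ is not constant, the image of $\Gal(\ov K/K)$ in ${\rm Aut}(E_{tor})$ is an open subgroup of $SL_2(\widehat\Z)$. The inertia group at a pole of $j(E)$ has infinite image in $SL_2(\Z_p)$. So $K(E[p^\infty])/K$ satisfies the assumption of Theorem \ref{Thm1}.

That assumption is not affected by finite extensions of $K$. It is also stable under composita: if $\fg\subset\fg_1\oplus\fg_2$ surjects onto both factors, the kernels of the two projections are commuting ideals, so every simple quotient of $\fg$ kills one of them. Therefore, until the end of the proof of Theorem \ref{Thm1}, we assume that
\begin{itemize}
\item[{\bf 1.}] $E[p^\infty]\subset E(L)$;
\item[{\bf 2.}] $E$ is the pull-back of the universal curve under a finite map $B_K\to X(N)$, for some $N\ge3$ prime to $p$;
\item[{\bf 3.}] $G$ is small, of dimension $d$.
\end{itemize}

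\subsection{The Mordell-Weil module} Put $\M=E(L)\otimes\Q_p/\Z_p$ and let $\X=\M^\vee$ be its Pontrjagin dual. Since $\M$ is divisible, $\X$ has no $p$-torsion. We have $\M[p^j]=E(L)/p^jE(L)$ and an injective Kummer map
\[ \kappa\colon\M\hookrightarrow\Hom(\Gal(\ov K/L),E[p^\infty]), \]
whose image consists of homomorphisms unramified outside $S$. The next lemma is the usual control argument (compare \cite{El} and \cite[\S4]{BL}).

\begin{lemma}\label{Control}
$\X$ is finitely generated over $\Z_p[[H]]$ for every open subgroup $H$ of $G$.
\end{lemma}

\begin{proof} Let $K_S$ be the maximal extension of $K$ unramified outside $S$. In the exact sequence
\[ H^1(K_S/L^H,E[p])\to H^1(K_S/L,E[p])^H\to H^2(H,E[p]) \]
the outer terms are finite. Hence so is $\M[p]^H$, and Nakayama's Lemma for compact modules \cite{BH} applies.
\end{proof}

\subsection{Valuations and the different}\label{Valuations}
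Choose a field isomorphism $\iota\colon\C\to\C_p$ and normalize valuations by $v(p)=1$. Each $B_F$ gives a Berkovich curve $B_F^{an}$ over $\C_p$; see \cite{Be} and \cite{CTT} for the facts recalled here.

The points of type 3 of $B_F^{an}$ are the real valuations of $F$ which extend $v$ and whose value group is larger than $\Q$. They are dense in every segment. Segments have a natural length, and a finite map multiplies lengths by its local degree.

Let $w$ be a valuation of type 3 of $\ov K$, and let $D_w$ be its decomposition group in $\Gal(\ov K/L)$. The completion $F_w$ is the field of convergent series $\sum_{i\in\Z}a_it^i$ with $a_i\in\C_p$. Here the \emph{parameter} $t$ is any element whose valuation generates $v(F_w^\times)/\Q\simeq\Z$, so the nonzero terms of a series have distinct valuations. The degree of a finite extension of such fields equals the index of the value groups.

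For a differential form put $v(f\,dt/t)=v(f)$. This does not depend on $t$, and $v(\dlog u)\ge0$ for all $u\neq0$. In a finite extension $F'_w/F_w$ the valuation of every form increases by the same amount
\[ \delta(F'/F;w)\ge0, \]
the (logarithmic) \emph{different}. It is additive in towers. If $F$ and $F'$ are both Galois over a subfield, it depends only on the restriction of $w$ to that subfield.

If $F'_w/F_w$ is Galois with group $\Gamma$ and $s$ is a parameter of $F'_w$, put
\[ i(\sigma)=v(\sigma s/s-1)=\min_{f\neq0}v(\sigma f/f-1)\qquad(\sigma\in\Gamma). \]
This function is invariant under conjugation and inversion, and $i(\sigma\tau)\ge\min\{i(\sigma),i(\tau)\}$. For a normal subgroup $A$ of $\Gamma$ and $\sigma\notin A$, with image $\ov\sigma$ in $\Gamma/A$, one has (Lemma \ref{Hilbert})
\begin{equation}\label{HT}
\delta(F'/F;w)=\sum_{\tau\neq1}i(\tau),\qquad i(\ov\sigma)=\sum_{a\in A}i(\sigma a).
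\end{equation}
In particular $i(\sigma)\le i(\ov\sigma)$. So the different of a compositum of Galois extensions is at most the sum of their differents.

A segment joining two points of type 3 can be lifted, compatibly, to all finite extensions, starting from any given valuation of $\ov K$ above its origin. By a \emph{path} we mean a finite concatenation of such lifts.

\section{Auxiliary lemmas}
We begin with a uniform continuity property of the different. The way slopes are bounded is the one used in \cite[\S4]{KRZ}.

\begin{lemma}\label{Lip}
Let $F/K$ be finite. There is a constant $\beta(F)>0$ such that, for all finite Galois extensions $F'\subset F''$ of $F$ unramified outside $S$, the function $\delta(F''/F';\cdot)$ is $\beta(F)$-Lipschitz on the points of type 3 of every segment of $B_F^{an}$.
\end{lemma}

\begin{proof} Fix a nonzero rational form $\omega$ on $B_F$. Enlarge $S$ so that it has at least three points and contains the zeros and poles of $\omega$. It is enough to consider a segment $I$ whose ends have type 2. Let $n=[F':F]$. Let $\Sigma$ be the smallest skeleton of $B_{F'}^{an}$ which contains the preimage of $I$ and the rays leading to the points above $S$.

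The function $\varphi=v(\omega)$ extends to a continuous function on $\Sigma$, affine on each edge \cite[Theorem 8.1.6]{Te}. By the slope formula \cite[Lemma 3.3.2]{BT}, the sum of its outgoing slopes at a vertex $x$ is
\[ k(x)=2g(x)-2+{\rm valence}(x), \]
and its slope on the ray leading to $P$ is $\ord_P\omega+1$. By the Riemann-Hurwitz formula, $\sum_xk(x)$ and $\sum_P|\ord_P\omega+1|$ are $n$ times their values for $F'=F$. Moreover $k(x)\ge0$, except at leaves of $\Sigma$ above the ends of $I$; there are at most $2n$ of these, and they have $k(x)\geq-1$. Hence
\[ \sum_x|k(x)|+\sum_P|\ord_P\omega+1|\le n\beta_0, \]
where $\beta_0$ depends only on $F$, $S$ and $\omega$.

Let $c$ be a number which is not the value of $\varphi$ at a vertex. Add up the outgoing slopes at all vertices where $\varphi<c$. The edges joining two such vertices cancel. So the absolute values of the slopes, at the points of bounded edges where $\varphi=c$, have sum at most $n\beta_0$.

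Since $\varphi$ is Galois invariant, it descends to a piecewise affine function $\varphi_{F'}$ on $I$. Above a general point of $I$ there are $n/e$ points, where $e$ is the local degree. At all of them $\varphi$ has the same value, and its slope is $e$ times that of $\varphi_{F'}$. Thus the slopes of $\varphi_{F'}$ are at most $\beta_0$ in absolute value. Finally $\delta(F''/F';\cdot)=\varphi_{F''}-\varphi_{F'}$.
\end{proof}

\subsection{Growth of the different} In this subsection $L/K$ is any extension unramified outside $S$ with small Galois group, and $K_n$ are its layers.

\begin{defin}
We say that $L/K$ is \emph{deep for $\iota$} if $\delta(K_n/K;w)\ge n-O(1)$ for some valuation $w$ of type 3. By Lemma \ref{Lip} this then holds for all $w$.
\end{defin}

If a subextension with small Galois group is deep for $\iota$, then so is $L/K$. The next lemma is an analogue of a theorem of Sen \cite{Sen} for local fields.

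\begin{lemma}\label{Growth}
For every $\iota$ and $w$ one has $\delta(K_n/K;w)\le n+O(1)$. If some place of $K$ has infinite inertia group in $L$, then $L/K$ is deep for every $\iota$.
\end{lemma}

\begin{proof} For $n\ge2$ and $\xi\in\fL_G^*$ let $u_{n,\xi}\in K_n^\times$ be a Kummer generator of $\chi^2_{n,\xi}$; it is unique up to $p^2$-th powers. Taking valuations in $K_{n,w}$, put
\[ \mu_n=\min\{1,\ \min_\xi v(\dlog u_{n,\xi})\},\qquad \delta_n=\delta(K_{n+1}/K_n;w). \]
The $p$-th roots of the $u_{n,\xi}$ generate $K_{n+1}$, so Lemma \ref{Kummer} gives
\[ \mu_n+\delta_n<\frac{p}{p-1}\le2. \]
If $\mu_n=1$ for all $n$, then $\delta_n<1$ for all $n$ and the upper bound follows.

Suppose that $\mu_n<1$. The restriction of $\chi^2_{n,\xi}$ to $G_{n+1}$ is $p\chi^2_{n+1,\xi}$. So, over $K_{n+1,w}$, the forms $\dlog u_{n,\xi}$ and $p\dlog u_{n+1,\xi}$ differ by a form of valuation at least $2$. It follows that $\mu_{n+1}=\mu_n+\delta_n-1<1$. By induction this holds from $n$ on, and summing gives $\delta(K_m/K;w)=m+O(1)$.

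Finally let an inertia group be generated by $\exp(p^eX)$, with $X\in\fL_G$ primitive. Take $n\ge\max\{e,2\}$ and $\xi$ with $\xi(X)=1$. Then $u_{n,\xi}$ has order prime to $p$ at some point of $B_{K_n}$. If $w$ lies above a sufficiently small circle of irrational radius around that point, then $v(\dlog u_{n,\xi})=0$. So $\mu_n=0$ for this $w$.
\end{proof}

For unramified $\Z_p$-extensions we use a comparison of weights, in the manner of Katz and Lang \cite{KL}.

\begin{lemma}\label{Zp}
Every $\Z_p$-extension of $K$ unramified outside $S$ is deep for some $\iota$.
\end{lemma}

\begin{proof} By Lemma \ref{Growth} we may assume that the extension is unramified. It is then given by a nonzero class $(u_n)$ in $V=H^1(B_K,\Q_p(1))$, with $K_n=K(u_n^{1/p^n})$. For each $\iota$ the Hodge-Tate projection
\[ \theta_\iota\colon V\otimes\C_p\to H^0(B_K,\Omega^1)\otimes_\iota\C_p \]
sends this class to $\lim\dlog u_n$ (see \cite{Co} and \cite[Lemma 3.24]{Sc}). If the limit is nonzero, then $v(\dlog u_n)$, computed in $K_w$, is eventually equal to a constant $c$. As $u_n$ is a $p^n$-th power in $K_n$, we get $c+\delta(K_n/K;w)\ge n$. So it suffices to show that $W=V\cap\bigcap_\iota\ker\theta_\iota$ is zero.

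Let $k_0\subset\C$ be a finitely generated field of definition of $B_K$. Since ${\rm Aut}(\C/k_0)$ permutes the $\iota$'s, $W$ is stable under $\Gal(\ov k_0/k_0)$. Let $r=\dim W$ and let $\psi$ be the character $(\det W)(-r)$. The connected geometric monodromy group of $V$ is semisimple \cite[4.2.9]{De}. Hence a power $\psi'$ of $\psi$ is a Galois character of the number field $k_1=k_0\cap\ov\Q$.

Every place of $k_1$ above $p$ is induced by an $\iota$ which maps $k_0$ into a finite extension of $\Q_p$. Over that local field $\ker\theta_\iota$ is a sum of copies of $\C_p(1)$. So $\psi$ has Hodge-Tate weight $0$, and it is finite on inertia \cite{Ta}. By class field theory $\psi'$ has finite order. But a Frobenius element of norm $q$ has eigenvalues of absolute value $q^{1/2}$ on $W$ and acts as $q$ on $\Q_p(1)$. Therefore $r=0$.
\end{proof}

\subsection{Tate lines} We return to the assumptions of section \ref{Standing}. Call a valuation $w$ of type 3 \emph{multiplicative} if $v(j(E))<0$. Then $E$ is a Tate curve over $K_w$, and we let $\ell_w=\Z_p(1)\subset T_pE$ be the corresponding saturated line. A point with Tate parameter $u$ is divided by $p^j$ by taking a $p^j$-th root of $u$. This gives the familiar local condition (cf. \cite{Gr})
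\begin{equation}\label{Local}
\kappa(m)(D_w)\subset\ell_w/p^j\ell_w\qquad\text{for all }m\in\M[p^j].
\end{equation}

The curve $X(N)$ has good reduction at $p$; let $x_0\in X(N)^{an}$ be the point which reduces to the generic point. Choose a cusp, with local coordinate $q^{1/N}$. For $r\in(0,\frac12)$ let $y_r$ be the maximal point of the disc $v(q^{1/N})\ge r$. It lies at distance $r$ from $x_0$. If $r$ is irrational, the valuations above $y_r$ are multiplicative.

\begin{lemma}\label{TwoLines}
Let $r\in(0,\frac12)$ be irrational and let $w$ lie above $y_r$. There are a valuation $w'$ above $y_r$ with $\ell_{w'}\neq\ell_w$, and a path from $w$ to $w'$ which has length at most $4r$ in $B_F^{an}$ for every finite $F/K$.
\end{lemma}

\begin{proof} We use the Newton polygons of the theory of the canonical subgroup \cite[Chapter 3]{Ka}. A supersingular residue disc of $X(N)$ has a coordinate $a$ lifting the Hasse invariant \cite[12.4]{KM}. On the formal group of the universal curve,
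\[ [p](Z)\equiv aZ^p \bmod (p,Z^{p+1}),\qquad [p](Z)\equiv({\rm unit})\,Z^{p^2}\bmod(p,a,Z^{p^2+1}). \]
Let $z_r$ be the maximal point of the disc $v(a)\ge r$. Its completed residue field $\Phi$ has value group $\Q+\Z r$.

We claim that $\Gal(\ov\Phi/\Phi)$ stabilizes no line of $T_pE$. Let $(P_k)$ be a primitive element of $T_pE$ and put $v_k=v(Z(P_k))$. The Newton polygons of $[p](Z)$ and $[p](Z)-Z(P_k)$ give
\[ v_1\in\Big\{\frac{1-r}{p-1},\frac{r}{p^2-p}\Big\},\qquad v_{k+1}\in\Big\{\frac{v_k-r}{p},\frac{r}{p^2-p},\frac{v_k}{p^2}\Big\}. \]
They also show that $v_{k+1}\le v_k/p$, and that $v_{k+1}=v_k/p^2$ as soon as $v_k\le r$. By induction $v_k\in\Q+b_kr$ for a rational number $b_k<1$, $b_k\neq0$. So the order of $v_k$ modulo $\Q+\Z r$ is at least a positive constant times $p^{2k}$, and the same is true of $[\Phi(P_k):\Phi]$. If the line spanned by $(P_k)$ were stable, this degree would be at most $p^k$. The claim follows.

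The segment from $y_r$ to $z_r$ has length $2r$. Lift it to a path from $w$ to some $w_1$. By the claim there is $\sigma\in\Gal(\ov K/\C(X(N)))$ which fixes $w_1$ and moves $\ell_w$. Put $w'=\sigma w$, so that $\ell_{w'}=\sigma\ell_w$. Follow the lifted segment from $w$ to $w_1$, and then its image under $\sigma$ back to $w'$. Lifting does not increase lengths, so this path has the required property.
\end{proof}

\begin{lemma}\label{Manin}
Let $w$ be multiplicative. The elements of $E(L)\otimes\Q_p$ whose Kummer class vanishes on $D_w$ form a subspace of dimension at most $2d$.
\end{lemma}

\begin{proof} Let $F$ be a finite subextension of $L/K$. The kernel of $H^1(F_w,V_pE)\to H^1(D_w,V_pE)$ is $H^1(\Delta,V_pE)$ for a closed subgroup $\Delta$ of $G$, so it has dimension at most $2d$. It therefore suffices to show that $E(F)\otimes\Q_p$ injects into $H^1(F_w,V_pE)$.

Let $P_1,\dots,P_s\in E(F)$ be independent, with Tate parameters $u_i\in F_w^\times$. Suppose that $\sum a_iP_i$, with $a_i\in\Z_p$, has trivial class in $H^1(F_w,T_pE)$. Then $\prod u_i^{a_i}$ is trivial in the $p$-adic completion of $F_w^\times/q^\Z$, where $q$ is the Tate period. So $\sum a_i\dlog u_i\in\Z_p\dlog q$. As $j(E)$ is not constant, $\dlog q\neq0$; let $\partial$ be the dual derivation of $F_w$. Then
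\begin{equation}\label{d2}
\sum a_i\,\partial(\partial u_i/u_i)=0.
\end{equation}

The Manin map $\mu\colon E(F)\to F$ is obtained by applying the Picard-Fuchs operator to an elliptic logarithm (see \cite{Ma} and \cite[\S4]{UV}). It is given by universal rational expressions in the coefficients of a Weierstrass equation, the coordinates of the point and their derivatives. Changing the equation or rescaling the derivation multiplies $\mu$ by a nonzero factor independent of the point. On the Tate curve the periods are $2\pi\sqrt{-1}$ and $\log q$, and the logarithm is $\log u$, so $\mu=\partial(\partial u/u)$. This is a formal identity of $q$-series, hence it is valid over $F_w$. Thus \eqref{d2} gives $\sum\iota^{-1}(a_i)\mu(P_i)=0$ in $F$.

It follows that the corresponding combination of complex elliptic logarithms is a $\C$-linear combination of periods. Let $U$ be the complement of $S$ in $B_F(\C)$ and $\mathbb V$ the local system of period lattices. We obtain $\sum\iota^{-1}(a_i)[P_i]=0$ in $H^1(U,\mathbb V)\otimes\C$, where $[P_i]$ is the monodromy class of the logarithm of $P_i$. Modulo any integer $n$ this class is the Kummer class of $P_i$, and $E(F)$ is finitely generated. So the $[P_i]$ are independent over $\Z$, hence over $\C$, and all $a_i$ vanish.
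\end{proof}

\subsection{Negligible modules}\label{Negl} Let $H$ be a small group of dimension $d$ and let $\eta\in\fL_H^*$ be primitive. Choose $h_1,\dots,h_d\in H$ whose logarithms form a basis of $\fL_H$, with $\eta(\log h_1)=1$ and $\eta(\log h_i)=0$ for $i\geq 2$. Let $\Lambda=\Z_p[[H]]$, with maximal ideal $\fm$, and let $I_n$ be the kernel of $\Lambda\to\Z_p[H/H_n]$.

The graded ring of $\Lambda$ for the $\fm$-adic filtration is the commutative polynomial ring $\bF_p[T_0,\dots,T_d]$, where $T_0$ is the class of $p$ and $T_i$ is the class of $h_i-1$ (see \cite{La} and \cite[\S8.7]{Wi}). Consequently $\Lambda$ is noetherian and the Artin-Rees lemma holds for $\fm$. Moreover, in a short exact sequence of finitely generated modules, the support of the graded module of the middle term is the union of the other two supports \cite{LvO}.

\begin{defin}
A finitely generated $\Lambda$-module $X$, killed by a power of $p$, is \emph{negligible} (for $\eta$) if the support of $\gr X$ does not contain the $T_1$-axis.
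\end{defin}

Since the support is a cone, this means that $\gr X$ is finitely generated over $\bF_p[T_0,T_2,\dots,T_d]$. Negligible modules are stable under submodules, quotients and extensions. So each finitely generated $X$ killed by a power of $p$ has a largest negligible submodule, and the quotient by it has no nonzero negligible submodule.

\begin{lemma}\label{Survive}
Let $X$ be a finitely generated $\Lambda$-module, killed by $p^j$ and without nonzero negligible submodules. Let $x\in X$ have order $p$. Then for all large $m$, and all $g\in H_m$ with $\chi^1_{m,\eta}(g)\neq0$, one has $(g-1)x\notin I_{m+j}X$.
\end{lemma}

\begin{proof} Write $g=g_0^{p^m}$, so that $(g-1)x=(g_0-1)^{p^m}x$. The class of $g_0-1$ in $\fm/\fm^2$ is a linear form $f$ in which $T_1$ occurs. If $(g-1)x$ belonged to $\fm^{p^m+1}x$, then $f^{p^m}$ would kill $\gr(\Lambda x)$, and $\Lambda x$ would be negligible. By the Artin-Rees lemma there is therefore a constant $C$, depending only on $x$ and $X$, such that $(g-1)x\notin\fm^{p^m+C}X$.

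On the other hand $p^j$ divides $\binom{p^{m+j}}{k}$ for $0<k<p^{m+1}$. Hence $I_{m+j}X\subset\fm^{p^{m+1}}X$.
\end{proof}

\begin{lemma}\label{Cyclo}
Let $Y$ be a finitely generated $\Lambda$-module such that $Y/pY$ is negligible, and let $k$ satisfy $p^{k-1}(p-1)\ge d$. For large $n$, the module $Y$ has no nonzero quotient which is free of finite rank over $\Z_p$ and is killed by the elements
\[ \Phi_{p^k}(h_1^{p^n}),\quad h_2^{p^n}-1,\quad\dots,\quad h_d^{p^n}-1, \]
where $\Phi_{p^k}$ is the cyclotomic polynomial.
\end{lemma}

\begin{proof} Let $\gr(Y/pY)$ be generated over $\bF_p[T_2,\dots,T_d]$ in degrees less than $C$, and let $Z$ be such a quotient. Then $T_i^{p^n}$ kills $\gr(Z/pZ)$ for $i\ge2$. So $\fm^{(d-1)p^n+C}$ kills $Z/pZ$. But $h_1$ makes $Z$ a free module over $\Z_p[\boldsymbol\mu_{p^{n+k}}]$. So $(h_1-1)^e$ does not kill $Z/pZ$ when $e<dp^n$. Hence $p^n\le C$.
\end{proof}

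\section{A continuation theorem for Kummer classes}
In this section $H$ is a small open subgroup of $G$, with fixed field $F$, and $\eta\in\fL_H^*$ is primitive. For a valuation $w$ of type 3 put
\[ e_m(w)=\delta(F_m(\eta,1)/F_m;w). \]
The group $H_m/H_{m+1}$ is central in $H/H_{m+1}$, so $F_m(\eta,1)$ is Galois over $F$. By Lemma \ref{Lip} all the functions $e_m$ are $\beta(F)$-Lipschitz on $B_F^{an}$.

\begin{thm}\label{UC}
Let $\gamma$ be a path from $w$ to $w'$. Assume that there are $c>0$ and an infinite set $\mathcal N$ of integers such that $e_m\ge c$ at all points of type 3 of $\gamma$, for all $m\in\mathcal N$. Let $M\subset\M[p^j]$ be an $H$-submodule whose dual has no nonzero negligible submodule, and let $\lambda\colon E[p^j]\to\Z/p^j$ be a homomorphism. If the characters $\lambda\circ\kappa(z)$, $z\in M$, all vanish on $D_w$, then they all vanish on $D_{w'}$, and conversely.
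\end{thm}

\begin{proof} Call a valuation $y$ of type 3 \emph{split} if all these characters vanish on $D_y$. We shall construct functions $s_m$, Lipschitz with a common constant, which separate the split points of $\gamma$ from the others.

Put $F'=F(E[p^j])$. Let $X=\Hom(M,\Z/p^j)$, a finitely generated $\Z_p[[H]]$-module by Lemma \ref{Control}. Each $\tau\in\Gal(\ov K/L)$ defines an element $x_\tau\in X$ by $x_\tau(z)=\lambda(\kappa(z)(\tau))$. Since $\Gal(\ov K/F')$ acts trivially on $E[p^j]$, we have
\begin{equation}\label{Conj}
x_{g\tau g^{-1}}=g\,x_\tau\qquad(g\in\Gal(\ov K/F')).
\end{equation}

\subsection{The functions $s_m$} Take $m$ so large that $F'\subset F_m$, and put $n=m+j$. Let $L_n/L$ be the extension cut out by the characters $\lambda\circ\kappa(z)$ with $z\in M^{H_n}$. It is Galois over $F'$ and unramified outside $S$. The map $\tau\mapsto x_\tau$ embeds $A_n=\Gal(L_n/L)$ in the finite group $X/I_nX$. By \eqref{Conj}, $\Gal(L_n/F_n)$ is a central extension of $H_n$ by $A_n$.

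The mod $p$ cohomology ring of a uniform group is generated in degree one \cite{La}. So restriction from $H^2(H_i,\bF_p)$ to $H^2(H_{i+1},\bF_p)$ is zero for every $i$. As $p^j$ kills $A_n$, the central extension therefore splits over $H_{n+j}$.

It follows that the $p^j$-th powers in $\Gal(L_n/F_{n+j})$ form a subgroup $R_n$ which maps isomorphically onto $H_{n+2j}$. By its description, $R_n$ is normal in $\Gal(L_n/F')$. Its fixed field $Y_n$ is a finite Galois extension of $F'$, with $\Gal(Y_n/F_{n+2j})=A_n$. Put
\[ s_m(y)=\delta(Y_n/F_{n+2j};y). \]
By Lemma \ref{Lip}, every $s_m$ is $\beta(F')$-Lipschitz on $B_{F'}^{an}$.

\subsection{Split points} Let $y$ be split. Its decomposition group in $\Gal(L_n/F')$ meets $A_n$ trivially. So it maps isomorphically onto the decomposition group $\Delta$ of $y$ in $\Gal(L/F')$.

For large $i$ one has $\Delta\cap H_i=\exp({\rm Lie}\,\Delta\cap p^i\fL_H)$. Hence, for large $m$, each element of $\Delta\cap H_{n+2j}$ is the $p^j$-th power of an element of $\Delta\cap H_{n+j}$. Thus the decomposition group of $y$ in $\Gal(L_n/F_{n+2j})$ is contained in $R_n$, and
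\begin{equation}\label{Zero}
s_m(y)=0\qquad\text{for all large }m.
\end{equation}

\subsection{Non-split points} Let $y$ be a point of type 3 of $\gamma$ which is not split. Choose $\tau\in D_y$ such that $x_\tau$ has order $p$, and let $m\in\mathcal N$ be large. All Galois groups in this step are those of the completions at $y$.

Since $e_m(y)\ge c$, the completed extension $F_m(\eta,1)/F_m$ has degree $p$, and a generator of its group has $i\ge c/(p-1)$. This generator has at most $p^{3jd-1}$ lifts to $F_{n+2j}$. By \eqref{HT}, one of them, say $\ov g$, satisfies $i(\ov g)\ge cp^{-3jd}$. Among the lifts of $\ov g$ to $Y_n$ choose $g$ with $i(g)$ maximal. Let $A\subset A_n$ be the decomposition group of $y$, so that $s_m(y)=\sum_{a\in A,\,a\neq1}i(a)$.

For $a\in A$ we have $i(a)\ge\min\{i(g),i(ga)\}=i(ga)$. So \eqref{HT} gives
\[ i(\ov g)=\sum_{a\in A}i(ga)\le i(g)+s_m(y). \]
Next consider the commutator $g\tau g^{-1}\tau^{-1}\in A$. By \eqref{Conj} it corresponds to $(g-1)x_\tau$ modulo $I_nX$, so it is nontrivial by Lemma \ref{Survive}. It is the product of $g$ and a conjugate of $g^{-1}$, hence
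\[ s_m(y)\ge i(g\tau g^{-1}\tau^{-1})\ge i(g). \]
The two inequalities together yield
\begin{equation}\label{Big}
s_m(y)\ge c':=\tfrac12cp^{-3jd}\qquad\text{for all large }m\in\mathcal N.
\end{equation}

By \eqref{Zero} and \eqref{Big}, a split point and a non-split point of $\gamma$ are at distance at least $c'/\beta(F')$ along $\gamma$ in $B_{F'}^{an}$. The points of type 3 are dense in $\gamma$. So either all of them are split or none is.
\end{proof}

\section{Mordell-Weil ranks}\label{SecMain}
We now prove Theorem \ref{Thm1}. We keep the assumptions of section \ref{Standing}, write $\fL=\fL_G$, and suppose that $E(L)$ has infinite rank.

\subsection{The direction $\xi$}\label{Direction} Let $W=E(L)\otimes\ov\Q_p$. It is the union of the finite dimensional spaces $W^{G_n}$. So for each $k\ge1$ there are infinitely many $n$ with $W^{G_{n+k}}\neq W^{G_{n+k-1}}$. For such $n\ge k$, a character $\chi^k_{n,\xi}$ of $G_n$ with $\xi$ primitive occurs in $W$.

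Let $\Xi_k$ be the set of primitive classes $\xi$ modulo $p^k$ for which this happens for infinitely many $n$. It is finite and nonempty. Restricting characters to $G_{n+1}$ shows that $\Xi_{k+1}$ maps to $\Xi_k$. Passing to the limit we find a primitive $\xi\in\fL^*$ such that
\begin{equation}\label{Freq}
\text{for every $k$, the character $\chi^k_{n,\xi}$ occurs in $W$ for infinitely many $n$.}
\end{equation}

Let $\fa\subset\fg$ be the intersection of the kernels of the $G$-conjugates of $\xi$. It is a proper ideal. The subgroup $\exp(\fa\cap\fL)$ is normal in $G$, with small quotient. Let $L'$ be its fixed field, with layers $K'_n$.

The algebra $\fg/\fa$ has a quotient which is simple or one dimensional. In the first case the corresponding subextension of $L'$ has an infinite inertia group, by the assumption of the theorem. In the second case it is a $\Z_p$-extension. By Lemmas \ref{Growth} and \ref{Zp}, $L'/K$ is deep for some $\iota$. We fix this $\iota$.

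\subsection{The group $H$ and the path}\label{Path} The points of $B_K^{an}$ above the $y_r$, $0<r<\frac12$, lie at bounded distance from each other. By Lemmas \ref{Lip} and \ref{Growth} there is an integer $C\geq 0$ such that
\[ \delta(K_n/K;w)\le n+C,\qquad\delta(K'_n/K;w)\ge n-C \]
for all $n$ and all $w$ of type 3 above these points. Hence
\[ \delta(K_nK'_{n+2C+1}/K_n;w)\ge1. \]
Choose conjugates $\xi_1,\dots,\xi_\rho$ of $\xi$ which span the annihilator of $\fa$ over $\Q_p$. There is then $k_0$ such that, for all $n\ge k_0$, the compositum of the fields $K_n(\xi_i,k_0)$ contains $K'_{n+2C+1}$. Put $c=1/(2\rho k_0)$. For each $w$ as above and each $n\ge k_0$ we can find $i$ and $b$, with $0\le b<k_0$, such that
\begin{equation}\label{Step}
\delta(K_n(\xi_i,b+1)/K_n(\xi_i,b);w)\ge2c.
\end{equation}

Fix $k_1\ge2$ with $p^{k_1-1}(p-1)\ge d$ and put $a=k_0+k_1$. For $0\le b<k_0$ let
\[ \fL^{(b)}=p^a\{X\in\fL:\xi(X)\in p^b\Z_p\},\qquad H^{(b)}=\exp\fL^{(b)}. \]
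Then $[\fL^{(b)},\fL^{(b)}]\subset p^{2a}\fL\subset p^{k_1}\fL^{(b)}$. In particular $H^{(b)}$ is small. Let $F^{(b)}$ be its fixed field. None of these choices depends on $r$. So we can now take an irrational $r\in(0,\frac12)$ such that
\[ 4r\,\beta(F^{(b)})\le c\qquad(0\le b<k_0). \]

Take $w$ above $y_r$. One pair $(i,b)$ satisfies \eqref{Step} for infinitely many $n$. Replacing $w$ by a conjugate over $K$, we may assume that $\xi_i=\xi$. Put
\[ H=H^{(b)},\qquad F=F^{(b)},\qquad\eta=p^{-a-b}\xi. \]
Then $\eta$ is primitive in $\fL_H^*$, and
\[ F_m=K_{m+a}(\xi,b),\qquad F_m(\eta,1)=K_{m+a}(\xi,b+1). \]
Thus $e_m(w)\ge2c$ for all $m$ in an infinite set $\mathcal N$.

Let $\gamma$ be the path from $w$ to $w'$ given by Lemma \ref{TwoLines}. It has length at most $4r$ in $B_F^{an}$. By the choice of $r$ we have $e_m\ge c$ along $\gamma$ for all $m\in\mathcal N$. So Theorem \ref{UC} applies to $\gamma$.

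\subsection{The local classes are negligible} Let
\[ \M_0=\{z\in\M:\ \kappa(hz)\text{ vanishes on }D_w\text{ for all }h\in H\} \]
and let $\Y=(\M/\M_0)^\vee\subset\X$.

\begin{prop}\label{Key}
$\Y/p\Y$ is negligible for $\eta$.
\end{prop}

\begin{proof} Let $\lambda,\lambda'\colon T_pE\to\Z_p$ be surjections with kernels $\ell_w$ and $\ell_{w'}$. These lines are distinct. So there is an integer $e$ such that, for every $j$, the kernel of $(\lambda,\lambda')\colon E[p^j]\to(\Z/p^j)^2$ is killed by $p^e$.

Let $M_j\subset\M[p^j]$ be the annihilator of the largest negligible submodule of $\X/p^j\X$. Its dual has no nonzero negligible submodule. For $z\in M_j$, condition \eqref{Local} says that $\lambda\circ\kappa(z)$ vanishes on $D_w$ and that $\lambda'\circ\kappa(z)$ vanishes on $D_{w'}$. By Theorem \ref{UC}, $\lambda'\circ\kappa(z)$ vanishes on $D_w$ too. Since $M_j$ is stable under $H$, we get $p^eM_j\subset\M_0$. Dually, the image of $p^e\Y$ in $\X/p^j\X$ is negligible.

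The $p$-power torsion of the noetherian module $\X/\Y$ has finite exponent. Hence $\Y\cap p^j\X\subset p^{e+1}\Y$ for large $j$. So $p^e\Y/p^{e+1}\Y$ is negligible. It is isomorphic to $\Y/p\Y$, because $\X$ has no $p$-torsion.
\end{proof}

\subsection{End of the proof of Theorem \ref{Thm1}} Choose $h_1,\dots,h_d\in H$ as in section \ref{Negl}. As a character with values in $\boldsymbol\mu_{p^\infty}$, the restriction of $\chi^{k_1+b}_{n+a,\xi}$ from $G_{n+a}$ to $H_n$ is $\chi^{k_1}_{n,\eta}$. By \eqref{Freq} the latter occurs in $W$ for infinitely many $n$. For these $n$ the module
\[ \mathcal P_n=\{Q\in E(F_{n+k_1})\otimes\Z_p:\ \Phi_{p^{k_1}}(h_1^{p^n})Q=0,\ \ h_i^{p^n}Q=Q\text{ for }i\ge2\} \]
has positive rank. It is stable under $H$, because $[\fL_H,\fL_H]\subset p^{k_1}\fL_H$ implies that $H_n/H_{n+k_1}$ is central in $H/H_{n+k_1}$.

The subspace of Lemma \ref{Manin} has finite dimension, so it is fixed by $H_n$ for large $n$. On the other hand $\mathcal P_n\otimes\Q_p$ has no nonzero vector fixed by $H_n$. So these two spaces meet trivially, and the image of $\mathcal P_n\otimes\Q_p/\Z_p$ in $\M/\M_0$ is not zero.

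The dual of this image is a nonzero quotient of $\Y$, free of finite rank over $\Z_p$. It is killed by $\Phi_{p^{k_1}}(h_1^{p^n})$ and by $h_i^{p^n}-1$ for $i\ge2$. As $n$ can be arbitrarily large, this contradicts Proposition \ref{Key} and Lemma \ref{Cyclo}. \qed

\begin{rem}\label{RemLeft}
The assumption on $\fg$ was used only at the end of section \ref{Direction}. So the conclusion holds whenever each unramified simple quotient of $\fg$ defines an extension which is deep for at least one $\iota$. We do not know whether this is always true. If it is, the assumption in Theorems \ref{Thm1} and \ref{Thm2} can be removed.
\end{rem}

\subsection{Applications} We drop the assumptions of section \ref{Standing}.

\begin{proof}[Proof of Theorem \ref{Thm2}] The condition is clearly necessary, so assume that $E[p^\infty]\not\subset E(L)$. Since $V_pE$ is irreducible, $E(L)[p^\infty]$ is finite. The group $G$ has an open pro-$p$ subgroup, while open subgroups of $\prod_{l\neq p}SL_2(\Z_l)$ have no infinite pro-$p$ quotient. So the prime-to-$p$ torsion of $E(L)$ is defined over a finite extension of $K$, and it is finite too.

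The rest is a standard argument (see \cite{Gr} and \cite[\S4.3]{BL}). Let $t=|E(L)_{tor}|$. By Theorem \ref{Thm1} there is a finite subextension $F$ such that $E(L)/E(F)$ is torsion. For $P\in E(L)$ and $g\in\Gal(L/F)$ the point $gP-P$ is torsion, so $tP\in E(F)$. Multiplication by $t$ thus maps $E(L)$, with finite kernel, into a finitely generated group.
\end{proof}

\begin{cor}
The rank of $E$ is bounded in any finite compositum of finitely ramified $p$-adic Lie extensions of $K$ of the following kinds:
\begin{itemize}
\item[{\bf 1.}] extensions with solvable Lie algebra;
\item[{\bf 2.}] extensions whose Lie algebra is generated, as an ideal, by the Lie algebras of the inertia groups;
\item[{\bf 3.}] fields generated by the $p$-power division points of finitely many points of $E'(K)$, where $E'/K$ is any elliptic curve.
\end{itemize}
\end{cor}

\begin{proof} The assumption of Theorem \ref{Thm1} is stable under composita and is obvious in the first two cases. In the third case the Lie algebra is abelian if $E'$ is isotrivial. Otherwise it is an extension of $\mathfrak{sl}_2$ by an abelian ideal, and the quotient $\mathfrak{sl}_2$ is ramified at the poles of $j(E')$.
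\end{proof}

\begin{ex}
Let $g_1,\dots,g_s$ generate topologically an open subgroup of $SL_n(\Z_p)$, with $n\geq 2$, $g_1\cdots g_s=1$ and some $g_i$ of infinite order. By Riemann's existence theorem they define a tower over $\C(t)$ branched at any $s$ given points. The rank of every non-isotrivial elliptic curve over $\C(t)$ is bounded in this tower.
\end{ex}

\appendix
\section{Ramification at points of type 3}
Here $F$ is a completed field of type 3, as in section \ref{Valuations}, and we omit $w$ from the notation. We shall use the following remark. If $v(f)\notin p\,v(F^\times)$, then the dominant term of $f$ has exponent prime to $p$, and so $v(df)=v(f)$. The first lemma is proved as for discrete valuations \cite[IV, \S1]{Se}.

\begin{lemma}\label{Hilbert}
The formulas \eqref{HT} hold for every finite Galois extension $F'/F$.
\end{lemma}

\begin{proof} Let $s$ be a parameter of $F'$ and $n=[F':F]$. Since $v(s)$ has order $n$ modulo $v(F^\times)$, the minimal polynomial $f=\sum a_kZ^k$ of $s$ over $F$ has degree $n$, and $a_0$ is a parameter of $F$. For $0<k<n$ we have $v(a_ks^k)\ge v(a_0)$. The inequality is strict, because $kv(s)\notin v(F^\times)$.

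Hence the term $da_0$ dominates the right hand side of $f'(s)\,ds=-\sum_{k<n}s^k\,da_k$. This gives
\[ v(f'(s))+v(s)=nv(s)+\delta(F'/F), \]
which is the first formula.

For the second, let $f$ be instead the minimal polynomial of $s$ over the fixed field of $A$. Then
\[ \prod_{a\in A}(s-\sigma as)=\sum_k(\sigma a_k-a_k)s^k. \]
Again the term with $k=0$ dominates, and its valuation is $i(\ov\sigma)+|A|\,v(s)$.
\end{proof}

\begin{lemma}\label{Kummer}
Let $0\le\mu\le1$ and let $F'/F$ be generated by the $p$-th roots of finitely many elements $u$ with $v(\dlog u)\ge\mu$. Then
\[ \delta(F'/F)<\frac{p}{p-1}-\mu. \]
\end{lemma}

\begin{proof} We may assume that $F'\neq F$. Choose $\sigma\neq1$ with $i(\sigma)$ maximal. For a parameter $s'$ of $F'$ the residue of $\sigma s'/s'$ is a $p$-th root of unity in characteristic $p$, so $i(\sigma)>0$. Let $z=u^{1/p}$ be one of the given generators which is moved by $\sigma$. Let $\ov\sigma$ be the restriction of $\sigma$ to $F(z)$.

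By maximality, $i(\sigma\tau)=i(\tau)$ for every $\tau\neq1$ in $\Gal(F'/F(z))$. So \eqref{HT} gives $i(\ov\sigma)=i(\sigma)+\delta(F'/F(z))$ and $\delta(F(z)/F)=(p-1)i(\ov\sigma)$. Hence $\delta(F'/F)<p\,i(\ov\sigma)$. Put $\alpha=\frac1{p-1}-i(\ov\sigma)$. It remains to show that $p\alpha\ge\mu$.

Write $z=\sum_{k=0}^{p-1}b_ks^k$, where $s$ is a parameter of $F(z)$ and $b_k\in F$. The nonzero terms have distinct valuations, so
\[ v(z)+\tfrac1{p-1}=v(\ov\sigma z-z)=i(\ov\sigma)+v(z-b_0). \]
Thus $\alpha=v(z-b_0)-v(z)\ge0$. Note also that $v(z-b_0)\notin v(F^\times)$.

If $\alpha=0$, then $v(u)\notin p\,v(F^\times)$. So $v(\dlog u)=0$ and $\mu=0$.

If $\alpha>0$, then $z=b_0(1+y)$ with $v(y)=\alpha\notin v(F^\times)$. Since $\alpha<\frac1{p-1}$, the element $u/b_0^p-1$ of $F$ has valuation $p\alpha\notin p\,v(F^\times)$. Therefore
\[ p\alpha=v(\dlog(u/b_0^p))=v(\dlog u-p\dlog b_0)\ge\mu. \qedhere \]
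\end{proof}

\end{document}
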